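\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled]{algorithm}
\usepackage{algorithmic}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\II}{\mathcal{I}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{\uppercase{Near-Quadratic Conforming Delaunay Refinement:\\
Construction and Analysis}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how many points must be added to a planar straight line graph
with $n$ vertices to make every segment a union of Delaunay edges.
Edelsbrunner and Tan showed in 1993 that $\Omega(n^2)$ points can be
necessary. The best upper bound known to us is Bishop's $O(n^{2.5})$.
We show that $O(n^2\log^2 n)$ points always suffice, and that
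$O(n^2\log n)$ suffice when the spread of the vertices is polynomial.
The same bounds hold for conforming triangulations with no obtuse angle.
The worst-case exponent of both problems is therefore $2$.
Our refinement follows a strategy from parallel Delaunay refinement:
at each scale it chooses a maximal independent set of candidates, and a
packing argument bounds the number chosen. Here the candidates are strips
that run across the input segments, and they are packed by a weight that
measures how fast a path across the segments can turn.
\end{abstract}

\section{Introduction}

A mesh generator based on the Delaunay triangulation has to make that
triangulation respect its input. Given a planar straight line graph
(PSLG), it adds Steiner points until every input segment is a union of
Delaunay edges. The result is a \emph{conforming Delaunay triangulation}.
Delaunay refinement \cite{Ruppert} obtains one by splitting segments whose
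diametral disks contain a point. The number of points it adds depends on
the local feature size, and small input angles need special treatment.

How many points are needed as a function of the number $n$ of input
vertices alone? Edelsbrunner and Tan \cite{ET} proved that the worst case
lies between $\Omega(n^2)$ and $O(n^3)$. Bishop \cite{Bishop} lowered the
upper bound to $O(n^{2.5})$, even for triangulations with no obtuse angle.
The difficulty is that a point placed on one segment forces a point on the
next, and such a chain can wind across the same segments for a very long
time.

In this paper, we close the polynomial gap by proving an upper bound of
$O(n^2\log^2 n)$. Our refinement has three stages.
\begin{enumerate}\setlength{\itemsep}{0pt}
\item Choose an independent set of ``heavy'' strips, one scale at a time.
\item Extend chains of points along the sides of these strips for $O(n)$
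steps.
\item Bend each unfinished chain into a point that is already present.
\end{enumerate}
The independent set has two properties.
\begin{itemize}\setlength{\itemsep}{0pt}
\item It is small. Its strips are disjoint and each has at least constant
weight, so there are only $O(n\log^2 n)$ of them.
\item It is maximal. As a result, every strip left empty by the second stage
is light, and we show that a chain in a light strip can be finished in
$O(n)$ steps.
\end{itemize}
A factor of $\log^2 n$ still separates our bound from the lower bound; we
do not prove $O(n^2)$. Also, our analysis concerns the number of points and
not the time needed to find them.

\subsection{Motivation and Related Work}

Our starting point is the parallel Delaunay refinement of Spielman, Teng,
and \"Ung\"or \cite{STU}. They sort the candidates for insertion into
classes by size and insert a maximal independent set at each iteration. By
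maximality, a candidate that survives must conflict with one that was
chosen, and packing limits how often this can happen. They use this
argument to count iterations, assuming that input angles are at least
$\pi/2$. We use it to count points, with no assumption on angles. Strips
take the place of their circumcircles, and a weight takes the place of
area.

Nonobtuse triangulations are Delaunay, and they have their own history.
Bern, Mitchell, and Ruppert \cite{BMR} showed that a polygon has one of
linear size. PSLGs are harder, because the two sides of each segment must
agree. Bounds close to $n^2$ have been known for general PSLGs only when
obtuse angles are allowed. Mitchell \cite{Mitchell} achieved maximum angle
$7\pi/8$ with size $O(n^2\log n)$, Tan \cite{Tan} achieved $11\pi/15$ with
size $O(n^2)$, and Bishop \cite{Bishop} achieved $\pi/2+\epsilon$ with size
$O(n^2/\epsilon^2)$.

Bishop's paper is the closest earlier work, and the ideas of
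Section~\ref{sec:paths} come from it: cutting triangles at their incircles,
propagating points along paths, bending those paths slightly, and closing
spirals into loops. He intercepts all long paths with $O(n)$ ``return
regions'' and may spend $\sqrt n$ new paths on each. We do not use return
regions. Our weight instead charges the new paths to the input edges that
make them necessary. To remove the dependence on the spread we skip the
scales at which a cluster acts as a single point, a familiar device in
meshing \cite{MPS}. The main new step is to bound the drift of a path that
circles such a cluster (Lemma~\ref{lem:shift}).

\section{Preliminaries}

\subsection{Input Domain}

The input $\Omega$ is a PSLG with at most $n$ vertices, not all on one line.
Since $n$ is only an upper bound, we may assume that it exceeds any fixed
constant. The \emph{spread} $\Delta$ is the ratio of the largest to the
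smallest distance between two vertices. Fix a triangulation $T$ of the
convex hull of $\Omega$ that has the same vertices and contains its
segments. It has fewer than $3n$ edges and fewer than $2n$ triangles.
From Section~\ref{sec:paths} on, \emph{vertex}, \emph{edge}, and
\emph{triangle} refer to $T$.

\subsection{Delaunay and Nonobtuse Triangulations}

A \emph{marking} is a finite set of points on the edges of $T$, called
\emph{marks}, that includes all vertices. It cuts the edges into
\emph{subsegments}. A point \emph{encroaches} a subsegment if it lies in the
open disk having that subsegment as a diameter. A marking is
\emph{Gabriel} if no mark encroaches any subsegment. Our main result is the
following.

\begin{theorem}\label{thm:main}
$T$ has a Gabriel marking of size
$O\bigl(n^2\min\{\log^2 n,\ \log(n\Delta)\}\bigr)$.
\end{theorem}

To pass to nonobtuse triangulations we use one published result. It is the
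theorem of Bern, Mitchell, and Ruppert \cite{BMR}, in the form given by
Bishop \cite{Bishop}.

\begin{theorem}\label{thm:bmr}
Let $V$ be a finite subset of the boundary of a triangle that includes its
corners. Suppose no point of $V$ encroaches a segment between consecutive
points of $V$. Then the triangle has a nonobtuse triangulation of size
$O(|V|)$ whose boundary vertices are exactly the points of $V$ and the
midpoints of those segments.
\end{theorem}

\begin{corollary}\label{cor:main}
Every PSLG with $n$ vertices has a conforming Delaunay triangulation, and a
conforming nonobtuse triangulation, of size $O(n^2\log^2 n)$. If the spread
is polynomial in $n$, the size is $O(n^2\log n)$.
\end{corollary}

\begin{proof}
Take the marking of Theorem~\ref{thm:main}. Each subsegment is a chord of an
empty circle, so it is an edge or a diagonal of a cell in the Delaunay
subdivision of the marks. Subsegments do not cross, so the cells can be
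triangulated using all of them. For the nonobtuse triangulation, apply
Theorem~\ref{thm:bmr} to every triangle of $T$. The pieces have the same
vertices along common edges.
\end{proof}

\section{Refinement Along Paths}\label{sec:paths}

\subsection{Wedges}

The incircle of a triangle touches it in three \emph{contact points}. The
two segments from a vertex $a$ of the triangle to the adjacent contact
points have equal length. They are the \emph{legs} of the \emph{wedge} with
\emph{apex} $a$. All our markings include the contact points, so a
subsegment lies within one leg of each triangle next to it.

Two points on the two legs at the same distance $r$ from the apex are
\emph{partners}. If the wedge has angle $\theta$, the distance between them
is the \emph{gap} $g=2r\sin(\theta/2)$. A mark on a leg is \emph{safe} in
the wedge if it encroaches no subsegment of the other leg.

\begin{lemma}\label{lem:local}
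If every mark is safe in every wedge that contains it, then the marking is
Gabriel.
\end{lemma}

\begin{proof}
In a triangle, draw around each vertex the disk whose radius is the length
of its legs. These three disks have disjoint interiors. The diametral disk
of a subsegment lies in the disk of its own wedge, so it is not encroached
by a point on the legs of the other two wedges. Hence, on the boundary of
any one triangle, no mark encroaches a subsegment.

For a subsegment $s=yy'$ let $\pi_s(z)=\ip{z-y}{z-y'}$, which is negative
exactly when $z$ encroaches $s$. Choose a mark $z$ and a subsegment $s$
minimizing $\pi_s(z)$, and suppose the minimum is negative. Then $z$ is not
on the line of $s$. The segment from the midpoint $o$ of $s$ to $z$ enters a
triangle next to $s$. It leaves that triangle at a point $q$ that encroaches
$s$. So $q$ is not a mark, and it is interior to a subsegment $s'$ of
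another edge of the triangle.

The affine function $f=\pi_{s'}-\pi_s$ is nonnegative at the ends of $s$ and
nonpositive at the ends of $s'$. Thus $f(o)\ge0\ge f(q)$. If both values
were zero, $f$ would vanish at all four ends, and $s$ and $s'$ would be
crossing diameters of one disk. So $f(o)>f(q)$. Since $z$ lies beyond $q$,
we get $f(z)<0$, contrary to the choice of $s$.
\end{proof}

\begin{lemma}\label{lem:safe}
Let $x$ be a mark on a leg at distance $r$ from the apex, with partner $x'$
and gap $g$. Then $x$ is safe in the wedge if $\theta\ge\pi/2$, or if $x'$
is a mark. It is also safe if $x'$ lies between two marks $y,z$ of its edge
with $|yz|\le h$ and
\[
|x'y|\ \le\ \max\{g^2/(2h),\ r(1-\cos\theta)\}.
\]
\end{lemma}

\begin{proof}
Let $s$ be a subsegment of the other leg, with ends at distances
$\alpha<\beta$ from the apex. Then
\[
\pi_s(x)=r^2-(\alpha+\beta)r\cos\theta+\alpha\beta
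=(\alpha+\beta)\,r(1-\cos\theta)-(r-\alpha)(\beta-r).
\]
This can be negative only if $\theta<\pi/2$ and $\alpha<r<\beta$, which
proves the first two claims. For the third, assume $\alpha<r<\beta$. Then
$s$ lies in $yz$, so $(r-\alpha)(\beta-r)\le|x'y|\min\{h,\beta\}$. As
$r^2(1-\cos\theta)=g^2/2$, the first term is at least
$\max\{g^2/2,\ \beta r(1-\cos\theta)\}$. Hence $\pi_s(x)\ge0$.
\end{proof}

The hypotheses of Lemma~\ref{lem:safe} remain true when more marks are
added. We can therefore treat each chain of marks separately, and chains
may cross one another.

\subsection{Circuits and Strips}

A \emph{link} joins two partners, other than the apex, in a wedge of angle
less than $\pi/2$. A \emph{path} is a sequence $x_0,\dots,x_m$ in which
consecutive points are linked and consecutive links lie in different
triangles. Let $e_j$ be the edge containing $x_j$. Let $\nu_j$ be the unit
normal of $e_j$ in the direction of travel, and let $u_j$ be the unit vector
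along $e_j$ that points to the right.

\emph{Step $j$} is the link from $x_{j-1}$ to $x_j$. It has gap $g_j$ and
lies at distance $r_j$ from its apex. A rotation about the apex takes
$(x_{j-1},u_{j-1},\nu_{j-1})$ to $(x_j,u_j,\nu_j)$. Its signed angle
$\theta_j$ is positive when the apex is on the left. The vector
$x_j-x_{j-1}$ bisects $\nu_{j-1}$ and $\nu_j$, and
\begin{equation}\label{eq:gap}
\tfrac{2}{\pi}\,r_j|\theta_j|\ \le\ g_j\ \le\ 2r_j .
\end{equation}

A path with $m\ge1$ is a \emph{circuit} if $(e_m,\nu_m)=(e_0,\nu_0)$ and no
other such pair repeats. Put $M=6n$. A circuit has at most $M$ steps, and
every path with $M$ steps contains one. For a circuit we write
$x_m=x_0+wu_0$ and call $w$ its \emph{shift}. We have
\begin{equation}\label{eq:turn}
\textstyle\sum_j\theta_j\in2\pi\mathbb{Z}
\qquad\text{and}\qquad \sum_j|\theta_j|\ge\pi/2 .
\end{equation}
The inequality holds because otherwise every step would advance in the
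direction $\nu_0$, and the path could not return to $e_0$.

Given a circuit and $t_-<0<t_+$, let $J_j=\{x_j+tu_j: t_-\le t\le t_+\}$.
Suppose that for each $j$ the intervals $J_{j-1}$ and $J_j$ lie on the legs
of the wedge of step $j$. Then $(J_0,\dots,J_m)$ is a \emph{strip} around
the circuit, of \emph{width} $h=t_+-t_-$. Points with the same $t$
\emph{correspond}, and they are at most $M$ links apart. Every subinterval
of $J_0$ generates a narrower strip.

We want to shift the points of a circuit gradually, so that the last one
lands either on $x_0$ or on a side of the strip. Let the \emph{target}
$t^*$ be the point of $[t_-,t_+]$ nearest to $-w$, so that
$|t^*|\le\min\{h,|w|\}$. Let $r_j(t)=r_j\pm t$ and $g_j(t)$ be the radius
and gap of step $j$ at offset $t$. The \emph{allowance} of step $j$ is
\[
\delta_j=\min_{t\text{ between }0\text{ and }t^*}\ 
\max\bigl\{g_j(t)^2/(2h),\ r_j(t)(1-\cos\theta_j)\bigr\}.
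\]
Since $g_j(t)$ is proportional to $r_j(t)$,
\begin{equation}\label{eq:allow}
|t^*|\le r_j/2\quad\Longrightarrow\quad
\delta_j\ge\max\Bigl\{\frac{g_j^2}{8h},\ \frac{g_j^2}{4r_j}\Bigr\}.
\end{equation}

\begin{definition}[Closable]
A strip is \emph{closable} if $\sum_j\delta_j\ge|t^*|$ for every circuit
formed by corresponding interior points of its intervals.
\end{definition}

\section{Refinement by Independent Strips}

We first describe a generic algorithm that works with any weight on the
edges. We then choose a weight whose total is small, and prove that it
makes every light strip closable.

\subsection{A generic algorithm}

Let $\mu$ be a measure on the edges with bounded density and total mass
$\|\mu\|$, and let $\kappa>0$. The \emph{weight} of a strip is
$\sum_{j=0}^m\mu(J_j)$. A strip is \emph{heavy} if its weight is at least
$\kappa$, and \emph{light} if its weight is at most $2\kappa$. (A strip may
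be both.) The \emph{candidates} are the heavy strips whose width is an
integer power of two. As the density is bounded, only finitely many widths
occur.

\begin{definition}[Independence]
Two candidates \emph{conflict} if an interval of one meets an interval of
the other on the same edge. Otherwise they are \emph{independent}.
\end{definition}

\begin{algorithm}[h]
\caption{Generic Conforming Refinement}\label{alg:main}
\begin{algorithmic}
\REQUIRE A triangulation $T$, a measure $\mu$, and a threshold $\kappa$
\STATE Let $\II$ be empty
\FOR{each candidate width $h$, from smallest to largest}
\STATE Add to $\II$ a maximal set of candidates of width $h$ that keeps
$\II$ independent
\ENDFOR
\STATE Let the \emph{seeds} be the vertices, the contact points, and the
ends of $J_0$ for each strip in $\II$
\STATE Mark every point within $3M$ links of a seed; call these marks
\emph{guards}
\FOR{each guard that is linked to a point that is not a guard}
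\STATE Continue its path and finish it, as in the proof of
Theorem~\ref{thm:generic}
\ENDFOR
\end{algorithmic}
\end{algorithm}

Call a point \emph{primary} if it is within $2M$ links of a seed. Packing
and maximality give the two parts of the next lemma.

\begin{lemma}\label{lem:mis}
(a) $|\II|\le3\|\mu\|/\kappa$.
(b) A strip with no primary point in the interior of $J_0$ is light.
\end{lemma}

\begin{proof}
(a) An edge carries at most three intervals of a strip, so the union of the
intervals of a candidate has measure at least $\kappa/3$. For independent
candidates these unions overlap only in vertices.

(b) Let $J'$ be a closed interval in the interior of $J_0$ whose length is
a power of two. Suppose the strip it generates is heavy. By maximality this
strip conflicts with a strip of $\II$ that is no wider, possibly itself. So
one of its intervals contains an end of an interval of the chosen strip.
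That end is within $M$ links of a seed. The corresponding point of $J'$ is
then primary, a contradiction.

Thus every such $J'$ generates a strip of weight less than $\kappa$. Any
closed interval in the interior of $J_0$ is covered by two of them, and the
claim follows by taking a limit.
\end{proof}

\begin{theorem}\label{thm:generic}
If every light strip is closable, then Algorithm~\ref{alg:main} produces a
Gabriel marking of size $O\bigl(n^2+n\|\mu\|/\kappa\bigr)$.
\end{theorem}

\begin{proof}
There are $N=O(n+\|\mu\|/\kappa)$ seeds. A seed has at most four links, and
any other point has at most one link on each side of its edge. So the guards
other than seeds lie on at most $4N$ paths of at most $3M$ steps. By
Lemma~\ref{lem:safe}, a guard is safe in every wedge except possibly where
it is linked to a point that is not a guard. Such a guard $y_0$ is exactly
$3M$ links from the seeds and ends one of these paths, so there are at most
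$4N$ of them. We make each one safe using at most $M$ new marks, all of
which are safe. Lemma~\ref{lem:local} then gives the theorem.

Continue the path as $y_0,y_1,\dots$ until it reaches a guard, has no
further link, or completes a circuit. One of these happens within $M$
steps. In the first two cases, mark all its points. They are safe because
all their links lead to marks.

In the third case the path ends with a circuit $x_0,\dots,x_m$, where
$x_0=y_a$. Mark $y_1,\dots,y_a$. The point $x_0$ is not primary. Let $J_0$
be the interval between consecutive primary points that contains it. We
claim that $J_0$ generates a strip around the circuit. If $J_{j-1}$ has no
seed in its interior, it lies on one leg of the wedge of step $j$, so $J_j$
is defined. And $J_j$ has no seed in its interior, since the corresponding
point of $J_0$ would be primary. This proves the claim.

The ends of every $J_j$ are within $3M$ links of a seed, so they are guards.
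By Lemma~\ref{lem:mis}(b) the strip is light, and hence closable. Choose a
monotone sequence $0=t_0,t_1,\dots,t_m=t^*$ with
$|t_j-t_{j-1}|\le\delta_j$, and mark the points $z_j=x_j+t_ju_j$. The point
$z_0$ is $x_0$. The point $z_m$ is either $x_0$ or a guard, so it is not
new.

In the wedge of step $j$, the partner of $z_{j-1}$ lies in $J_j$, within
$\delta_j$ of the mark $z_j$. It lies between $z_j$ and an end of $J_j$, so
$z_{j-1}$ is safe there by Lemma~\ref{lem:safe}. Symmetrically, so is $z_j$.
A new point $z_j$ is not a seed, and so lies only in the wedges of steps $j$
and $j+1$. Finally, $x_0$ is safe on the side away from step~1, where it is
linked to the mark that precedes it.
\end{proof}

\subsection{Choosing the weight}

By \eqref{eq:gap} and \eqref{eq:turn}, every circuit has
$\sum_j g_j/r_j\ge1$. So if $\sum_j h/r_j$ is small, some gap is much larger
than $h$, and this gap lets the path jump to a side of the strip. This
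suggests the density $1/r$ at distance $r$ from each end of each edge. That
density has infinite mass, so we keep it only at certain scales.

Let $K=n^4$, and let $N_v(\rho)$ be the number of vertices within distance
$\rho$ of the vertex $v$, including $v$.

\begin{definition}[Quiet]
Let $v$ be an end of an edge $e$. A distance $r>0$ is \emph{quiet} for
$(e,v)$ if
\[
r\le|e|/K\qquad\text{and}\qquad N_v(Kr)<2N_v(r/K).
\]
Otherwise it is \emph{busy}. It is \emph{weighted} if it is busy when $K$ is
replaced by $2K$.
\end{definition}

Let $\mu_{e,v}$ have density $1/r$ at each point of $e$ whose distance $r$
from $v$ is weighted, and density $0$ elsewhere. Let $\mu$ be the sum of all
the measures $\mu_{e,v}$.

\begin{lemma}\label{lem:mass}
The density of $\mu$ is bounded, and
$\|\mu\|=O\bigl(n\min\{\log^2 n,\log(n\Delta)\}\bigr)$.
\end{lemma}

\begin{proof}
A weighted distance is at least $1/(2K)$ times the smallest distance between
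two vertices. So the density is bounded, and
$\|\mu_{e,v}\|\le\ln(2K\Delta)$. Also,
\[
\|\mu_{e,v}\|\le\ln(2K)+\int_0^\infty
\log_2\frac{N_v(2Kr)}{N_v(r/(2K))}\,\frac{dr}{r}
\le\ln(2K)+\ln(4K^2)\log_2 n ,
\]
because each jump of $\log_2N_v$ contributes its size times $\ln(4K^2)$ to
the integral. There are fewer than $6n$ pairs $(e,v)$.
\end{proof}

\begin{lemma}\label{lem:busy}
If an interval $J\subseteq e$ of length $h$ contains a point at a busy
distance $r$ from $v$, then $\mu_{e,v}(J)\ge\min\{1/4,\ h/(2r)\}$.
\end{lemma}

\begin{proof}
Every distance in $[r/2,2r]$ is weighted. The part of $J$ at these distances
has length at least $\min\{h,r/2\}$ and density at least $1/(2r)$.
\end{proof}

\subsection{Closing light strips}

Throughout this subsection, $\kappa<1/10$ is a sufficiently small absolute
constant and $n$ is sufficiently large. The constants hidden by $O(\cdot)$
depend on neither. Put $\eps=3/K$.

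Fix a light strip of width $h$ and a circuit $x_0,\dots,x_m$ in its
interior. An \emph{incidence} is a pair $(j,v)$ in which $v$ is an end of
$e_j$. Its \emph{length} is $|x_j-v|$. The incidence is \emph{tied} if its
length is quiet for $(e_j,v)$ and at most $n^2h$, and is \emph{free}
otherwise. Step $j$, with apex $a$, is \emph{central} if both $(j-1,a)$ and
$(j,a)$ are tied, and is \emph{free} otherwise. Define
\[
S=\sum_{(j,v)\text{ free}}\frac1{|x_j-v|},\qquad
\ell^2=\sum_{j\text{ free}}g_j^2,\qquad
\tau=\sum_{j\text{ free}}|\theta_j|,\qquad
G=\sum_{j\text{ central}}g_j ,
\]
where the last three sums run over steps.

\begin{theorem}\label{thm:close}
Every light strip is closable.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:free} below, every free step has $r_j\ge2h\ge2|t^*|$. By
\eqref{eq:allow}, the allowances of the free steps sum to at least
$\ell^2/(8h)$. If $\ell\ge3h$, this exceeds $h\ge|t^*|$ and we are done.

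So let $\ell<3h$. Lemma~\ref{lem:round} gives a radius $R\le G$ such that
$|w|\le R/4$ and every central step has $R/2\le r_j\le2R$. By
\eqref{eq:allow} and the Cauchy--Schwarz inequality, the allowances of the
central steps sum to at least $G^2/(8MR)\ge G/(8M)$. On the other hand,
Lemmas~\ref{lem:free} and~\ref{lem:shift} give
\[
|t^*|\le|w|=O(\ell^2S+\eps G)=O\bigl(\kappa\ell^2/h+G/n^4\bigr).
\]
For small $\kappa$ and large $n$ this is at most
$\ell^2/(8h)+G/(8M)\le\sum_j\delta_j$.
\end{proof}

Theorem~\ref{thm:main} follows from Theorem~\ref{thm:generic},
Theorem~\ref{thm:close}, and Lemma~\ref{lem:mass}. It remains to prove the
lemmas used above.

\begin{lemma}\label{lem:free}
We have $hS\le5\kappa$ and $\tau\le\pi\ell S$, and every free step has
$r_j\ge2h$.
\end{lemma}

\begin{proof}
The strip has weight at most $2\kappa<1/4$. By Lemma~\ref{lem:busy}, the
incidences of busy length contribute at most $4\kappa$ to $hS$. The other
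free incidences are longer than $n^2h$ and contribute at most
$2(M+1)/n^2\le\kappa$.

For a free step, $1/r_j$ is a term of $S$, so $r_j\ge h/(5\kappa)\ge2h$.
Each term is used by at most two steps. So \eqref{eq:gap} gives
$\tau\le\frac\pi2\sum_{j\text{ free}}\ell/r_j\le\pi\ell S$.
\end{proof}

From now on we assume $\ell<3h$, so that $\tau\le15\pi\kappa$ is small. The
next two lemmas show that the circuit is then nearly a circle.

\begin{lemma}\label{lem:center}
There is a tied incidence. Moreover, there is a vertex $c$ such that
$|v-c|\le\eps|x_j-v|$ for every tied incidence $(j,v)$.
\end{lemma}

\begin{proof}
If no incidence were tied, every step would be free, and $\tau\ge\pi/2$ by
\eqref{eq:turn}. Let $c$ be the vertex of a shortest tied incidence.

Consider a tied incidence $(j,v)$ of length $r$. We claim that every
distance in $[r,\max\{r,h\}]$ is quiet for $(e_j,v)$. This is clear if
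$r\ge h$. If $r<h$, each distance in $[r,h]$ occurs on $J_j$, and a busy one
would give $\mu(J_j)\ge1/4$ by Lemma~\ref{lem:busy}.

Let $D=|v-c|$. Every gap is at most $2n^2h$, so
$D\le2(M+1)n^2h\le Kh/2$. Suppose that $D>\eps r$. Let $\rho_v$ be the
number in $[r,\max\{r,h\}]$ closest to $D$. Then
\[
2D/K\le\min\{D,h\}\le\rho_v\le\max\{r,D\}<KD/3 .
\]
Define $\rho_c$ in the same way from the shortest tied incidence. Its length
is at most $r$, so $2D/K\le\rho_c<KD/3$ as well.

The disks $B(v,\rho_v/K)$ and $B(c,\rho_c/K)$ have radii less than $D/3$.
They are disjoint, and both lie in $B(v,K\rho_v)$ and in $B(c,K\rho_c)$.
Since $\rho_v$ is quiet, the first disk contains more vertices than the
second. Since $\rho_c$ is quiet, the second contains more than the first.
This is a contradiction.
\end{proof}

Let $d_j$ be the distance from $x_j$ to the nearer end of $e_j$. Call the
index $j$ \emph{anchored} if it has a tied incidence $(j,v_j)$. Then
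$|x_j-v_j|\le|e_j|/K$, so $v_j$ is the nearer end and $|v_j-c|\le\eps d_j$.
Both indices of a central step are anchored. Put $\eta=\tau+M\eps$, which is
small.

\begin{lemma}\label{lem:round}
After reflecting the plane if necessary, there is an $R>0$ such that:
\begin{enumerate}\setlength{\itemsep}{0pt}
\item[(a)] $x_j-c=Ru_j+O(\eta R)$ for all $j$, and $d_j=R+O(\eta R)$ for all
anchored $j$. In particular, $|w|=O(\eta R)$, and $r_j=R+O(\eta R)$ for
central steps.
\item[(b)] The gaps of the free steps sum to $O(\eta R)$, and $G\ge R$.
\item[(c)] Every unit vector is within angle $\pi/4$ of $u_j$ for some
anchored $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
For anchored $i$ write $x_i=v_i+\hat d_iu_i$, where $\hat d_i=\pm d_i$. Let
$i<k$ be consecutive anchored indices. If a central step joins them, then
$\hat d_k=\hat d_i$. Otherwise all steps between them are free. Let $L$ be
the sum of their gaps and $\tau'$ the sum of their absolute angles. Each of
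these steps points within angle $\tau'$ of $\nu_i$, and
$|v_k-v_i|\le\eps(d_i+d_k)$. Hence
\[
L/2\ \le\ \ip{x_k-x_i}{\nu_i}\ \le\ (\tau'+\eps)(d_i+d_k).
\]
Comparing components along $u_i$ now gives
$|\hat d_k-\hat d_i|\le3(\tau'+\eps)(d_i+d_k)$. So
$\hat d_k/\hat d_i=1+O(\tau'+\eps)$.

Multiplying these ratios shows that all the $\hat d_i$ have one sign, which
we make positive by a reflection. It also shows that they equal
$R+O(\eta R)$, where $R$ is the first of them. The gaps of the free steps
between anchored indices therefore sum to $O(\eta R)$.

Now let $k$ be the first anchored index and $i$ the last. The steps before
$k$ and after $i$ are free, and they point within angle $\tau$ of
$\nu_0=\nu_m$. Let $L$ be the sum of their gaps. Since
$\ip{x_m-x_0}{\nu_0}=0$, we have $\ip{x_k-x_i}{\nu_0}\ge L/2$. But $u_k$ and
$u_i$ are within angle $\tau$ of $u_0$, so both $\ip{x_k-c}{\nu_0}$ and
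$\ip{x_i-c}{\nu_0}$ are $O(\eta R)$. Thus $L=O(\eta R)$, which proves the
first half of (b). Every index is joined to an anchored one by free steps,
so (a) follows.

Every central step has its apex on the left, so its angle is positive. If
$\sum_j\theta_j\le0$, then $\sum_j|\theta_j|\le2\tau$, contrary to
\eqref{eq:turn}. Hence $\sum_j\theta_j\ge2\pi$. By \eqref{eq:gap},
$G\ge\frac2\pi\cdot\frac R2(2\pi-\tau)\ge R$.

Finally, consider the partial sums of the angles at the anchored indices.
The first is at most $\tau$, the last is at least $2\pi-\tau$, and
consecutive ones differ by less than $\pi/2$. This proves (c).
\end{proof}

The bound $|w|=O(\eta R)$ is too weak to close the circuit, since the total
allowance may be as small as about $R/n$. To improve it we use the fact that
edges do not cross.

\begin{lemma}\label{lem:shift}
$|w|=O(\ell^2S+\eps G)$.
\end{lemma}

\begin{proof}
Let $p_j=\ip{x_j-c}{\nu_j}$, the signed distance from $c$ to the line of
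$e_j$. By Lemma~\ref{lem:round}(a), $p_j=O(\eta R)$. We first express $w$ in
terms of the $p_j$. The apex of step $j$ lies on both $e_{j-1}$ and $e_j$.
The step is perpendicular to the bisector of its wedge, and has direction
$(\nu_{j-1}+\nu_j)/(2\cos(\theta_j/2))$. It follows that
\[
|x_j-c|^2-|x_{j-1}-c|^2=\frac{g_j\,(p_{j-1}+p_j)}{\cos(\theta_j/2)} .
\]
Summing over $j$, the left side becomes $w\ip{x_0+x_m-2c}{u_0}$, which is
$w(2R+O(\eta R))$. Therefore
\begin{equation}\label{eq:w}
|w|=O\Bigl(\frac1R\sum_{j=1}^m g_j\bigl(|p_{j-1}|+|p_j|\bigr)\Bigr).
\end{equation}

Call an index $j$ \emph{radial} if it is anchored or $d_j\ge2R$, and
\emph{short} otherwise. A radial index has $d_j\ge R/2$. We claim that it
also has $|p_j|\le2\eps R$.

This is clear if $j$ is anchored. So let $d_j\ge2R$, and suppose that
$|p_j|>2\eps R$. By Lemma~\ref{lem:round}(c), there is an anchored $i$ such
that $u_i$ is within angle $\pi/4$ of the direction from $c$ to the nearest
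point on the line of $e_j$. The edge $e_i$ starts within $2\eps R$ of $c$,
hence strictly on the same side of that line as $c$. It runs in direction
$u_i$ for a length of at least $KR/2$. So it crosses the line at distance
$O(\eta R)$ from $c$. The crossing is less than $2R$ from $x_j$, and thus is
interior to $e_j$. Edges of $T$ do not cross, so the claim holds.

For the short indices we use the following observation. If two edges extend
at least $d$ on both sides of points $x$ and $y$, respectively, then the
angle $\phi$ between them satisfies
\begin{equation}\label{eq:cross}
\sin\phi\le|xy|/d .
\end{equation}
Indeed, if $\sin\phi>0$, the law of sines shows that their lines meet within
distance $|xy|/\sin\phi$ of both $x$ and $y$.

For a step $a$, let $\sigma_a$ be the largest value of $1/d_i$ over the short
indices $i\in\{a-1,a\}$, or $0$ if neither is short. A step with
$\sigma_a>0$ is free. For short $i$, the number $1/d_i$ is a term of $S$, so
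$\sum_a\sigma_a\le2S$.

Let $j$ be short, and walk along the indices from $j$ toward an anchored
index. Put $j_0=j$. While $j_l$ is short, let $j_{l+1}$ be the next index on
the walk that is radial or has $d_{j_{l+1}}\ge d_{j_l}$. The sequence ends
at a radial index, and $d_{j_{l+1}}\ge d_{j_l}/4$ throughout.

Let $L_l$ be the sum of the gaps between $j_l$ and $j_{l+1}$. These steps
are free, so $\nu_{j_l}$ and $\nu_{j_{l+1}}$ make an angle of at most
$\tau$. By \eqref{eq:cross} they differ by $O(L_l/d_{j_l})$. Since
$d_{j_l}<2R$,
\[
|p_{j_l}-p_{j_{l+1}}|\le L_l+2R\,|\nu_{j_l}-\nu_{j_{l+1}}|
=O(RL_l/d_{j_l}).
\]
For each step $a$ between $j_l$ and $j_{l+1}$, its index $i$ nearer to $j$
is short and has $d_i\le d_{j_l}$. Also $d_j\le d_{j_l}$. Hence
$1/d_{j_l}\le\min\{\sigma_a,1/d_j\}$.

Summing over $l$, we find that each index $j$ of a step $b$, whether short
or radial, satisfies
\[
|p_j|\le2\eps R+O\Bigl(R\sum_a g_a\min\{\sigma_a,\sigma_b\}\Bigr).
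\]
By Lemma~\ref{lem:round}(b), all the gaps sum to $O(G)$. So \eqref{eq:w}
gives
\[
|w|=O\Bigl(\eps G+\sum_{a,b}g_ag_b\min\{\sigma_a,\sigma_b\}\Bigr).
\]
Only free steps contribute to the double sum, and each term is at most
$(g_a^2\sigma_b+g_b^2\sigma_a)/2$. The double sum is therefore at most
$\ell^2\sum_a\sigma_a\le2\ell^2S$.
\end{proof}

\section{Discussion}

Corollary~\ref{cor:main} and the $\Omega(n^2)$ lower bound of Edelsbrunner
and Tan \cite{ET} determine the worst-case size of conforming Delaunay
triangulations up to a factor of $O(\log^2 n)$. They do the same for
nonobtuse triangulations, since these are Delaunay. The upper bound for
Delaunay triangulations is self-contained. The one for nonobtuse
triangulations also uses Theorem~\ref{thm:bmr}.

Both logarithms come from Lemma~\ref{lem:mass}. The number of vertices near
the end of an edge can double $\log n$ times as the scale grows, and we put
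weight on $O(\log n)$ scales around each doubling. Theorem~\ref{thm:generic}
does not depend on this choice. Any measure of bounded density and mass
$O(n)$ that makes all light strips closable, for a constant $\kappa$, would
give the optimal bound. We made no attempt to optimize $K$ or $\kappa$.

We close with two conjectures. The first has also been raised by Bishop.
\begin{itemize}\setlength{\itemsep}{0pt}
\item Every PSLG with $n$ vertices has a conforming nonobtuse triangulation
of size $O(n^2)$.
\item A conforming Delaunay triangulation of size $n^2\log^{O(1)}n$ can be
computed in polylogarithmic parallel time with $n^2\log^{O(1)}n$ work.
\end{itemize}

\end{document}
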